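\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention*}{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\QH}{\widetilde{\mathrm{QH}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}

\title[Quasi-morphisms in all dimensions and degrees]{Quasi-morphisms on diffeomorphism groups:\\ all dimensions and all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
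Bowden, Hensel and Webb constructed infinitely many independent quasi-morphisms on $\Diff_0(S)$, for $S$ a closed oriented surface of positive genus. We extend their theorem in two directions. First, we show that for a closed connected manifold $M$, the group $\Diff_0(M)$ has an unbounded quasi-morphism if and only if $M$ is a surface other than the sphere. The new case is dimension four, the last open case of a question of Burago--Ivanov--Polterovich. In fact, in all dimensions at least three every element is a product of eight commutators. Second, we show that $\Diff_0(S)$ has a non-abelian free subgroup all of whose bounded cohomology classes, in every degree, extend to $\Diff_0(S)$.
\end{abstract}

\maketitle

\section{Introduction}

Quasi-morphisms are the main tool for showing that a perfect group is not uniformly perfect, and they account for the lowest interesting degree of bounded cohomology. The identity component $\Diff_0(M)$ of the diffeomorphism group of a closed manifold is perfect \cite{Th}, and the work of Burago--Ivanov--Polterovich \cite{BIP} raised the following problem.

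\begin{question}
For which closed manifolds $M$ does $\Diff_0(M)$ carry an unbounded quasi-morphism, or at least an unbounded conjugation-invariant norm?
\end{question}

There is no such norm for spheres and $3$-manifolds \cite{BIP}. Tsuboi \cite{T1,T2} proved the same in all dimensions other than two and four, and for even-dimensional manifolds without handles of middle index. On the other hand, Bowden, Hensel and Webb \cite{BHW} showed that the space $\QH(\Diff_0(S_g))$ of quasi-morphisms modulo bounded functions is infinite dimensional for the oriented surfaces $S_g$ of genus $g\geq1$. Kimura--Kuno \cite{KK} and B\"oke \cite{Bo1,Bo2} extended this to all non-orientable surfaces. Dimension four remained open. Our main result completes the answer.

\begin{theorem}\label{thm:main}
For a closed connected smooth manifold $M$ the following are equivalent.
\begin{enumerate}
\item $\QH(\Diff_0(M))$ is infinite dimensional.
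\item $\Diff_0(M)$ is not uniformly perfect.
\item $\Diff_0(M)$ has an unbounded conjugation-invariant norm.
\item $M$ is a surface other than $S^2$.
\end{enumerate}
\end{theorem}

The new part of this statement holds with uniform constants and without compactness. Let $\beta(M)\leq\dim M+1$ be the least number of open balls which suffices to cover any given compact subset of $M$.

\begin{theorem}\label{thm:bounded}
Let $M$ be a connected smooth manifold without boundary, of dimension at least three. The time-one map of any compactly supported isotopy of $M$ is a product of $8$ commutators of such maps, and has fragmentation norm at most $8\beta(M)+7$.
\end{theorem}

\noindent The uniformity is also new in dimensions $2m\geq6$. There the known bounds on commutator length were $4k+11$ \cite{T2} and $2k+7$ \cite{FRY}, where $k$ is the number of $m$-simplices in a triangulation. (In odd dimensions the bound $4$ is known, see \cite{FRY}.) The fragmentation bound is optimal up to a universal factor for \emph{every} closed $M$, because a diffeomorphism with full support has norm at least $\beta(M)$.

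For surfaces, we strengthen the theorem of \cite{BHW} to all degrees. That theorem says that the exact bounded cohomology $EH^2_b(\Diff_0(S_g))$ is infinite dimensional.

\begin{theorem}\label{thm:degrees}
For $g\geq1$ there is a free subgroup $F_2<\Diff_0(S_g)$ of rank two such that the restriction
\[EH^k_b(\Diff_0(S_g))\longrightarrow H^k_b(F_2)\]
is surjective for every $k\geq2$.
\end{theorem}

\noindent The target is infinite dimensional for $k=2$ \cite{Br} and $k=3$ \cite{So}, and for all $k\geq 2$ by the recent preprint \cite{Free}. The same therefore holds for $EH^k_b(\Diff_0(S_g))$. This consequence for $k\geq4$ is our only use of \cite{Free}. For \emph{measure-preserving} groups, infinite dimensionality in all degrees is due to Brandenbursky \cite{Bra}, whose classes are defined by integrating against the invariant measure.

\subsection*{Outline of proof: finger moves}
As in \cite{BIP,T1,T2}, we follow a middle-dimensional skeleton $P$ during an isotopy and record how it meets a second such skeleton $Q$. In even dimensions, intersection points are created by finger moves and cancelled by Whitney moves. Tsuboi treats them with the Whitney trick, which is not available in dimension four.

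We never need to find a Whitney disk. A finger move takes place near an arc, and arcs can be moved out of the way. So all finger moves can be done at once, inside a single ball, and likewise for the Whitney moves. In between, the intersection points only travel inside the top cells of $P$ and $Q$, which also lie in balls. Putting finger moves first is a familiar device in $4$-manifold topology (see e.g.\ \cite{Q2,GH}). What we add is that it yields a factorisation of bounded length. The odd-dimensional case of this step and the displacement argument which ends the proof come from \cite{BIP,T1}.

\subsection*{Building cocycles}
We deduce Theorem~\ref{thm:degrees} from a version of the Bestvina--Fujiwara criterion \cite{BF} in all degrees (Theorem~\ref{thm:BFhigher}). For acylindrically hyperbolic groups the extension of bounded classes is due to Frigerio--Pozzetti--Sisto \cite{FPS}, and some big mapping class groups are treated in \cite{Big}. The group $\Diff_0(S_g)$ is simple, so it is not acylindrically hyperbolic. We read a word in $F_2$ along each geodesic of the curve graph of \cite{BHW}. Whether a borderline letter is read is decided by a random threshold, in such a way that fellow-travelling geodesics disagree with exponentially small probability. The use of visual metrics for this purpose is in the spirit of \cite{Ha}.

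\subsection*{The case of homeomorphisms}
Theorem~\ref{thm:degrees} holds equally for $\Homeo_0(S_g)$, acting on the graph of topological curves \cite[Remark~3.2]{BHW}. In dimension four one cannot pass to homeomorphisms by smooth approximation. We use topological transversality instead, and prove the following in Appendix~\ref{sec:top}.

\begin{theorem}\label{thm:top}
Let $M$ be a closed connected topological manifold of dimension at least three. Then every element of $\Homeo_0(M)$ is a product of $16$ commutators, and the fragmentation norm is bounded.
\end{theorem}

\subsection*{Further directions}
We do not know the optimal number of commutators in Theorem~\ref{thm:bounded}. We also do not determine the higher bounded cohomology of $\Diff_0(M)$ when $\dim M\geq3$.

\section{Background}\label{sec:bg}

\begin{convention*}
Manifolds have no boundary, and are smooth outside the appendix. Isotopies are compactly supported and start at the identity. A \emph{ball} is an open set diffeomorphic to $\R^n$.
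\end{convention*}

\subsection{Fragmentation and isotopy extension}
Let $\G(N)$ be the group of time-one maps of isotopies of $N$. For open $U\subset N$ we regard $\G(U)$ as a subgroup of $\G(N)$. For a connected manifold $M$ of dimension $n\geq 2$, let $\B$ be the union of the groups $\G(B)$ over all balls $B\subset M$. This set is invariant under conjugation, and its word norm $\|\cdot\|$ is the \emph{fragmentation norm}. We use four standard facts.

\begin{enumerate}
\item[(F1)] If $U\subset M$ is a disjoint union of balls, then $\G(U)\subset\B$. Every element of $\B$ is conjugate in $\G(M)$ into $\G(V)$, for any non-empty open $V$.
\item[(F2)] If open sets $U_1,\dots,U_j$ cover a compact set $S$, then every diffeomorphism supported in $S$ and sufficiently $C^1$-close to the identity lies in $\G(U_1)\cdots\G(U_j)$. In particular, the groups $\G(U)$ with $U$ in an open cover of $N$ generate $\G(N)$.
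\item[(F3)] The group $\G(\R^n)$ is perfect \cite{Th}.
\item[(F4)] Let $X\subset N$ be closed and $U\subset N$ open. If an isotopy $f_t$ satisfies $f_t(X)\subset U$ for all $t$, then $f_1\in\G(U)\,\G(N-X)$.
\end{enumerate}

For (F1), shrink the support towards the centres of the balls and move these finitely many points. For (F4), cut off the generating vector field to get an isotopy $g_t$ of $U$ which agrees with $f_t$ near $X$. Then $g_t^{-1}f_t$ is an isotopy of $N-X$.

\subsection{Bounded cohomology and actions on hyperbolic spaces}
The bounded cohomology $H^k_b(\Gamma)$ of a group $\Gamma$ is computed by the bounded invariant functions $\Gamma^{k+1}\to\R$ with the homogeneous coboundary $\partial$. Every class has an alternating representative. The subspace $EH^k_b(\Gamma)$ consists of the classes $[\partial\Phi]$ where $\Phi$ is invariant but possibly unbounded.

Let $\Gamma$ act on a $\delta$-hyperbolic graph $X$ with base vertex $o$. A hyperbolic element $u$ has an oriented quasi-axis $A_u$ through the points $u^jo$, and an attracting point $u^+\in\partial X$. Following \cite{BF}, write $u\sim v$ if translates of $A_u$ fellow travel $A_v$, with matching orientations, for arbitrarily long times. So if $u\nsim v$, then for each $r$ there is a bound on the length of a geodesic which $r$-fellow travels translates of both. We say that the action satisfies \emph{(BF)} if there are hyperbolic elements $g_1\nsim g_2$ with no common fixed point in $\partial X$.

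\begin{theorem}[{\cite[Proposition~2]{BF}}]\label{thm:BF}
If (BF) holds, there are hyperbolic elements $f_1,f_2,\dots$ with $f_i\nsim f_i^{-1}$, and $f_i\nsim f_j^{\pm1}$ for $i\neq j$.
\end{theorem}

\begin{theorem}[{\cite[Sections~3--5]{BHW}}]\label{thm:BHW}
For $g\geq 1$ the graph $\mathcal{C}^\dagger(S_g)$ of essential simple closed curves is hyperbolic, and the action of $\Diff_0(S_g)$ on it satisfies (BF).
\end{theorem}

\section{Finger moves}\label{sec:fingers}

A \emph{$c$-complex} in an $n$-manifold $N$ is a set $C$ filtered by closed subsets $C^0\subset\dots\subset C^c=C$ of $N$, such that each $C^j-C^{j-1}$ is a submanifold of dimension $j$. Throughout this section $A\subset N$ is a properly embedded submanifold of dimension $a$, and $C$ is a $c$-complex. We assume that $a,c\leq n-2$ and that either
\begin{itemize}
\item $a+c<n$ and $A\cap C=\emptyset$, or
\item $a+c=n$ and $C$ is a submanifold transverse to $A$.
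\end{itemize}
Put $e=a+c+1-n\leq1$. Call $f\in\G(N)$ \emph{transverse} if $fA$ is transverse to $C$, which for $e\leq0$ means disjoint from $C$. Transverse elements are $C^1$-dense.

Let $\G_A$ and $\G_C$ be the groups of time-one maps of isotopies which preserve $A$, respectively $C$, at all times. Write $f\approx f'$ if $f'\in\G_C\,f\,\G_A$.

\begin{definition}
Suppose $e\geq0$. A \emph{box} for $(A,C)$ is an embedded cube $D=[-2,2]^n$ with coordinates
\[(x,y,z,w)\in\R^e\times\R^{a-e}\times\R^{c-e}\times\R,\]
extending to a neighbourhood of $D$ in which
\[C=\{y=0,\ w=0\},\qquad A=\{z=0,\ w=\rho(x,y)\}\]
for a smooth function $\rho$ with $|\rho|<2$. The box is \emph{flat} if $\rho\equiv1$.

A \emph{finger move} in a flat box $D$ is an element $u\in\G(\Int D)$ such that $D$, with the same coordinates, is a box for $(uA,C)$. A \emph{finger system} is a product of finger moves in finitely many disjoint flat boxes. If $e<0$, the only finger system is the identity.

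We write $f\to f'$ if $f'\approx uf$ for some finger system $u$ for $(fA,C)$.
\end{definition}

The relation $\to$ depends only on $\approx$-classes, since $h\in\G_C$ conjugates finger systems for $(fA,C)$ to finger systems for $(hfA,C)$. The codimension hypothesis says that $a-e\geq1$ and $c-e\geq1$, and so $n\geq e+3$. It enters through the following lemma.

\begin{lemma}\label{lem:separate}
Let $D$ be a finite disjoint union of boxes for $(A,C)$, and let $D'$ be a finite disjoint union of flat boxes. Then there is an isotopy preserving both $A$ and $C$ which moves $D'$ off $D$.
\end{lemma}

\begin{proof}
Call an isotopy \emph{admissible} if it preserves $A$ and $C$. In each box of $D$ consider the vector field
\[-y\cdot\partial_y-z\cdot\partial_z-\chi(w)\,(y\cdot\partial_y\rho)\,\partial_w,\]
where $\chi=1$ on the range of $\rho$ and $\chi=0$ near $\pm2$. It is tangent to $A$ and $C$, and its forward flow preserves the box. Cutting it off just outside the box, we get admissible isotopies which move $D$ into any given neighbourhood of $\Pi=D\cap\{y=z=0\}$. In the same way, $-x\cdot\partial_x-y\cdot\partial_y-z\cdot\partial_z$ moves $D'$ admissibly into any neighbourhood of the union of arcs $\gamma=D'\cap\{x=y=z=0\}$.

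Each arc of $\gamma$ meets $A$ in one point and $C$ in another. The sets $\Pi\cap A$ and $\Pi\cap C$ have dimension $e<\min(a,c)$. So small translations along $A$ and $C$, cut off near these points, move the points off $\Pi$. Then $\gamma\cap\Pi$ is a compact subset of $N-(A\cup C)$. Since $\dim\gamma+\dim\Pi=e+2<n$, an isotopy of $N-(A\cup C)$ removes it.

Hence there are admissible isotopies whose time-one maps satisfy $\varphi D\cap\varphi'D'=\emptyset$, and $\varphi^{-1}\varphi'$ is as required.
\end{proof}

\begin{lemma}\label{lem:order}
The relation $\to$ is transitive. Moreover, if $f\to f'$ and $f\to f''$, then there is $g$ with $f'\to g$ and $f''\to g$.
\end{lemma}

\begin{proof}
Let $u'$ be a finger system for $(fA,C)$, and let $\varphi$ be the time-one map of an isotopy preserving $fA$ and $C$. Then $\varphi u'\varphi^{-1}$ is again a finger system. Also $\varphi u'\varphi^{-1}f\approx u'f$, because $\varphi\in\G_C$ and $f^{-1}\varphi f\in\G_A$. So we are free to move the boxes of $u'$ by Lemma~\ref{lem:separate}, whose proof did not use transversality.

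Now let $u$ be a finger system for $(fA,C)$ and $u'$ one for $(ufA,C)$. The boxes of $u$ are boxes for $(ufA,C)$, so we may assume that the boxes of $u'$ avoid them. The latter are then flat boxes for $(fA,C)$ as well. Thus $u'u$ is a finger system for $(fA,C)$, which proves transitivity.

If $u$ and $u'$ are both finger systems for $(fA,C)$, we again make their boxes disjoint, and take $g=uu'f=u'uf$.
\end{proof}

We next break a generic isotopy into finger moves and their inverses.

\begin{lemma}\label{lem:path}
If $f_t$ is a smooth, compactly supported path of transverse elements, then $f_0\approx f_1$.
\end{lemma}

\begin{proof}
Let $\xi_t$ be the generating vector field. We look for a compactly supported field $\eta_t$ tangent to $C$ such that $\xi_t-\eta_t$ is tangent to $f_tA$. Away from $C$ take $\eta_t=\xi_t$, and away from $f_tA$ take $\eta_t=0$. Near an intersection point, choose coordinates depending smoothly on $t$ in which $f_tA$ and $C$ are complementary coordinate subspaces, and take the component of $\xi_t$ parallel to $C$. A partition of unity on $N\times[0,1]$ combines these choices.

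The flow $h_t$ of $\eta_t$ preserves $C$. The embeddings $h_t^{-1}f_t|_A$ have velocity tangent to their image, so this image is constant. Hence $f_0^{-1}h_1^{-1}f_1\in\G_A$.
\end{proof}

Call $f$ \emph{linked} if there is a sequence $\id=f_0,\dots,f_j=f$ such that for each $i$ either $f_i\to f_{i+1}$, or $e=1$ and $f_{i+1}\to f_i$.

\begin{lemma}\label{lem:generic}
Every transverse element is linked.
\end{lemma}

\begin{proof}
Let $f_t$ be an isotopy to the given element. After a perturbation relative to the endpoints, the track $A\times[0,1]\to N$ is transverse to the strata of $C$. The preimage $\Lambda$ of $C$ is empty if $e<0$. If $e=0$ it is finite and maps to the top stratum. If $e=1$ it is a $1$-manifold, and by jet transversality we may assume that $t$ is a Morse function on it. Transversality of $f_t$ fails only at the points of $\Lambda$ (for $e=0$) or at the critical points (for $e=1$). There are finitely many of these, and we may assume that they occur at distinct times. By Lemma~\ref{lem:path} it suffices to study one such time $t_0$, with exceptional point $q\in N$.

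Choose coordinates at $q$ with $C=\{y=0,w=0\}$ and $T_q(f_{t_0}A)=\{z=0,w=0\}$. For $t$ near $t_0$, the submanifold $f_tA$ is locally a graph
\[z=\zeta_t(x,y),\qquad w=\rho_t(x,y).\]
Its intersections with $C$ are the zeros of $r_t(x)=\rho_t(x,0)$. Transversality of the track gives $\partial_tr\neq0$. If $e=0$, put $\nu(t)=r_t$ and choose the sign of $w$ so that $\nu'<0$. If $e=1$, the Morse condition gives $\partial_x^2r\neq0$. We choose the sign of $w$ to make this positive, put $\nu(t)=\min r_t$, and reverse time if necessary so that $\nu'<0$. In both cases $\nu(t_0)=0$.

Fix a small $\eps>0$ such that $|\rho_t|<\eps$ on the cube
\[D_t=\{|x|,|y|,|z-\zeta_t(x,y)|,|w|\leq\eps\}\]
for all $t$ near $t_0$. Let $v_s$ be the flow of $-\chi\,\partial_w$, where $\chi=1$ near $q$ and $\chi$ is supported in the interior of all these cubes. For $(t,s)$ near $(t_0,0)$, the element $v_sf_t$ is transverse unless $s=\nu(t)$. Take $t_-<t_0<t_+$ close to $t_0$, and $s$ slightly larger than $\nu(t_-)$. The points $(t_+,0)$ and $(t_-,s)$ are joined by a path above the graph of $\nu$, so Lemma~\ref{lem:path} gives
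\[f_{t_+}\approx v_sf_{t_-}.\]

It remains to see that $v_s$ is a finger move for $(f_{t_-}A,C)$. On $D_{t_-}$ replace $z$ by $z-\zeta_{t_-}$. Since $r_{t_-}>0$, we can reparametrise the $w$-interval as $[-2,2]$, smoothly in $(x,y)$, so that $\rho_{t_-}(x,y)$ goes to $1$, and $0$ goes to $0$ when $y=0$. After rescaling the other coordinates, $D_{t_-}$ is a flat box. As $v_s$ changes only $w$, it carries the graph to another graph. Thus $f_{t_-}\to f_{t_+}$.
\end{proof}

The following factorisation is the key step. Its length does not depend on the isotopy.

\begin{proposition}\label{prop:factor}
Let $f$ be linked.
\begin{enumerate}
\item If $e\leq0$ and $fA\cap C=\emptyset$, then $f\in\G(N-C)\,u\,\G(N-A)$ for a finger system $u$.
\item If $e=1$, let $T_C$ and $T_A$ be any open neighbourhoods of $C$ and $A$. Then
\[f\in b\,\G(N-C)\,b'\,\G(N-A),\]
where $b$ and $b'$ are conjugate in $\G(N)$ into $\G(T_C)$ and $\G(T_A)$ respectively.
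\end{enumerate}
\end{proposition}

\begin{proof}
(1) By transitivity $\id\to f$. So $f=h_1uk_1$, where the isotopy $h_t$ preserves $C$ and the isotopy $k_t$ preserves $A$. In particular $uA\cap C=\emptyset$. The isotopy $h_tuk_tu^{-1}$ keeps $uA$ in $N-C$, and (F4) gives $fu^{-1}\in\G(N-C)\,\G(N-uA)$. This is the claim.

(2) By Lemma~\ref{lem:order} and induction along a linking sequence, there is $g$ with $\id\to g$ and $f\to g$. Hence
\[f=u_1^{-1}\,h\,u_2\,k,\qquad h\in\G_C,\quad k\in\G_A,\]
where $u_1$ is a finger system for $(fA,C)$ and $u_2$ is one for $(A,C)$. Contracting $(y,w)$ to $0$ in the boxes of $u_1$ gives $\varphi\in\G_C$ which moves these boxes into $T_C$. Thus $T=\varphi^{-1}T_C$ is a neighbourhood of $C$ with $u_1\in\G(T)$. By (F4) we have $h\in\G(T)\,\G(N-C)$, so $u_1^{-1}h$ lies in this set as well. Contracting $(z,w-1)$ to $0$ in the boxes of $u_2$ treats $u_2k$ in the same way.
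\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Let $M$ be connected of dimension $n\geq3$, and put $m=\lfloor n/2\rfloor$. Fix a smooth triangulation with skeleta $P^j$, and let $P=P^m$. Let $\mu\colon M\to[0,1]$ be linear on the simplices of the barycentric subdivision, equal to $1$ at the vertices in $P$ and to $0$ at the others. Then $\mu^{-1}(1)=P$, and $K=\mu^{-1}(0)$ is a complex of dimension $n-1-m<n/2$.

\subsection{The complement of the skeleton}
The next two lemmas are versions of arguments from \cite{BIP,T1}, see also \cite{FRY}.

\begin{lemma}\label{lem:compress}
For every compact $S\subset M-P$ there is a compact $K_0\subset K$ with the following property. For each neighbourhood $V$ of $K_0$ there is $F\in\G(M-P)$ with $F(S)\subset V$ and $\mu\circ F\leq\mu$.
\end{lemma}

\begin{proof}
Let $r\geq 0$ be the linear extension of the combinatorial distance from a vertex of the subdivision. It is proper and varies by at most $1$ on each simplex. A point with $0<\mu<1$ lies on a segment from $P$ to $K$ in the smallest simplex containing it. The velocity $v$ of this segment satisfies $d\mu(v)=-1$ and $|dr(v)|\leq1$. Any smooth local extension of $v$ satisfies $d\mu(v)<-1/2$ and $|dr(v)|<2$ nearby, in every simplex. These conditions are convex, so they hold for some smooth vector field on $M-(P\cup K)$.

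Put $r_0=\max_Sr+4$ and $K_0=K\cap\{r\leq r_0\}$. Cut the field off outside the compact set $\{\eps\leq\mu\leq\max_S\mu,\ r\leq r_0\}$. Its time-two map sends $S$ into $\{\mu\leq\eps,\ r\leq r_0\}$, which lies in $V$ for small $\eps$.
\end{proof}

\begin{lemma}\label{lem:displace}
Every $g\in\G(M-P)$ is a product of two commutators and satisfies $\|g\|\leq4\beta(M)+1$.
\end{lemma}

\begin{proof}
Let $S\subset M-P$ be compact and take $K_0$ as above. Since $2\dim K<n$, there are arbitrarily small $\varphi\in\G(M-P)$ with $\varphi K_0\cap K=\emptyset$. By (F2) we may assume $\|\varphi\|\leq\beta(M)$. Choose a neighbourhood $V$ of $K_0$ so small that $W=\varphi V$ is disjoint from $V$ and has compact closure in $M-(P\cup K)$. Lemma~\ref{lem:compress} shows that $S$ is displaced by a conjugate of $\varphi$, and that $S$ can be moved into $W$. Applied to $\overline W$, it also gives $F\in\G(M-P)$ such that $\mu<\min_{\overline W}\mu$ on $F^iW$ for all $i\geq1$. The sets $F^iW$, $i\geq0$, are therefore pairwise disjoint.

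After conjugation we may thus assume $g\in\G(W)$. By (F2) and (F3), $g=g_1\cdots g_s$ with $g_i=[a_i,b_i]$ and $a_i,b_i\in\G(B_i)$ for balls $B_i\subset W$. Write $x^{(i)}=F^ixF^{-i}$ and $H=\prod_{i=0}^{s-1}(g_{i+1}\cdots g_s)^{(i)}$. Comparing both sides on each $F^iW$ gives
\[g=[H,F]\cdot\Big[\prod_{i=1}^sa_i^{(i)},\ \prod_{i=1}^sb_i^{(i)}\Big].\]
The second commutator lies in $\B$ by (F1). By the first paragraph, $\supp H\cup\supp F$ is displaced by some $\varphi'$ with $\|\varphi'\|\leq\beta(M)$. Then $[H,F]=[[H,\varphi'],F]$ is a product of four conjugates of $\varphi'^{\pm1}$.
\end{proof}

\subsection{Dimension at least three}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Let $f\in\G(M)$, and choose a relatively compact open set $M_0$ with $f\in\G(M_0)$. Choose $\psi\in\G(M)$ such that the open simplices of $Q=\psi P$ are transverse to those of $P$ near $\overline{M_0}$. Put $Q^{m-1}=\psi P^{m-1}$ and $N_j=M_0-P^{j-1}$, with $N_0=M_0$.

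We write $\mathcal X\prec\mathcal Y$ if every element of $\mathcal X$ is a $C^1$-limit of elements of $\mathcal Y\cap\G(M_0)$. As $\G(M_0)$ is a topological group, such relations can be multiplied and composed. Factors from $\B$ can always be moved to the left.

Apply Lemma~\ref{lem:generic} and Proposition~\ref{prop:factor}(1) in $N_j$, with $A=P^j\cap N_j$ and $C=Q\cap N_j$. Finger systems lie in $\B$ by (F1), so
\begin{align*}
\G(N_j)&\prec\G(M-Q)\,\G(N_{j+1})&&\text{if }j+m\leq n-2,\\
\G(N_j)&\prec\B\,\G(M-Q)\,\G(N_{j+1})&&\text{if }j+m=n-1.
\end{align*}
Hence $\G(M_0)\prec\B\,\G(M-Q)\,\G(N_{n-m})$. If $n$ is odd, then $N_{n-m}\subset M-P$.

If $n=2m$, put $N'=N_m-Q^{m-1}$. The same results for $A=P\cap N_m$ and $C=Q^{m-1}\cap N_m$ give
\[\G(N_m)\prec\B\,\G(N')\,\G(M-P).\]
In $N'$, both $P$ and $Q$ are submanifolds of codimension $m\geq2$. Each has a neighbourhood contained in a disjoint union of balls of $M$, namely tubular neighbourhoods of its open $m$-simplices. So Proposition~\ref{prop:factor}(2) and (F1) give
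\[\G(N')\prec\B^2\,\G(M-Q)\,\G(M-P).\]

For either parity we conclude that $f=f'f''$, where $f'\in\B^4\,\G(M-Q)\,\G(M-P)$ and $f''\in\G(M_0)$ is as small as we like. Let $B$ be a ball containing the finite set $P\cap Q\cap\overline{M_0}$. By (F2) we may assume $f''\in\G(M-P)\,\G(B)\,\G(M-Q)$. Conjugating by the last factor, we find that $f$ is conjugate to an element of
\[\B^5\,\G(M-Q)\,\G(M-P).\]

Since $\G(M-Q)=\psi\,\G(M-P)\,\psi^{-1}$, Lemma~\ref{lem:displace} gives $\|f\|\leq5+2(4\beta(M)+1)$. Each of the first six factors is conjugate into $\G(M-P)$, and replacing a factor by a conjugate costs one commutator. What remains is a single element of $\G(M-P)$, which costs two more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (4)$\Rightarrow$(1) is \cite{BHW,KK,Bo1,Bo2}. (Statements for $\Homeo_0$ pass to the dense subgroup $\Diff_0$, because homogeneous quasi-morphisms are $C^0$-continuous \cite{BHW}.) Quasi-morphisms are bounded on commutators, so (1)$\Rightarrow$(2). Commutator length is a conjugation-invariant norm, so (2)$\Rightarrow$(3). Finally, by \cite{BIP} every conjugation-invariant norm is bounded when the fragmentation norm is. This is the case for $S^1$ and $S^2$ by \cite{BIP}, and in higher dimensions by Theorem~\ref{thm:bounded}. Thus (3)$\Rightarrow$(4).
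\end{proof}

\subsection{Why surfaces are different}
For two curves on a surface we have $a=c=e=1$, and Lemma~\ref{lem:separate} fails because $\Pi$ is the whole box. A finger move may then have to wait for an earlier one.

\section{Bounded cohomology in higher degrees}\label{sec:degrees}

In view of Theorem~\ref{thm:BHW}, the following result implies Theorem~\ref{thm:degrees}.

\begin{theorem}\label{thm:BFhigher}
Suppose that $\Gamma$ acts on a hyperbolic graph $X$ and that (BF) holds. Then there is a free subgroup $F_2<\Gamma$ such that $EH^k_b(\Gamma)\to H^k_b(F_2)$ is surjective for all $k\geq2$.
\end{theorem}

For elements of $\Gamma$, we write $d(x,y)$ and $\langle y,z\rangle_x$ for the distance and the Gromov product of the corresponding points in the orbit of $o$. We take $\delta$ to be the constant in the four-point condition.

\subsection{Reading words along geodesics}
Take $f_1,\dots,f_4$ from Theorem~\ref{thm:BF}. To the letters $\ell=a,b,a^{-1},b^{-1}$ of $F_2$ assign the pairs
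\[(u_\ell,v_\ell)=(f_1,f_2),\quad(f_3,f_4),\quad(f_2^{-1},f_1^{-1}),\quad(f_4^{-1},f_3^{-1}).\]
These eight elements are pairwise inequivalent. In particular their attracting points are distinct.

For small $\eps>0$, the chain construction of visual metrics gives a symmetric function $\varrho$ on $X\cup\partial X$ which satisfies the triangle inequality and is bounded above by $\exp(-\eps\langle\cdot,\cdot\rangle_o)$, and below by a fixed positive multiple of this \cite[\S5]{Va}. Let $L$ be a large constant. For $u=f_i^{\pm1}$ let $\alpha_u(p)$ be the truncation to $[0,1]$ of $2-\exp(\eps L)\varrho(p,u^+)$. For $x,y\in\Gamma$, an integer $t$ and a letter $\ell$, put
\[\sigma_{xy}(t,\ell)=\sup_{g\in\Gamma,\ d(x,g)=t}\ \min\big\{\alpha_{u_\ell^{-1}}(g^{-1}xo),\ \alpha_{v_\ell}(g^{-1}yo)\big\},\]
with $\sup\emptyset=0$. Given a threshold $\theta\in(0,1)$, call $(t,\ell)$ \emph{active} for $(x,y)$ if $\sigma_{xy}(t,\ell)>\theta$. This notion is $\Gamma$-invariant.

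\begin{lemma}\label{lem:markers}
There is $R$ such that the following holds for all large $L$ and all $\theta$.
\begin{enumerate}
\item[(M1)] Two active pairs for $(x,y)$ satisfy either $|t-t'|\leq R$ and $\ell=\ell'$, or $|t-t'|>L/2$. So the active pairs fall into clusters, and there are finitely many of these. We call them \emph{markers}. Each marker has a letter, and a \emph{position}, which is its least $t$.
\item[(M2)] The markers of $(y,x)$ correspond to those of $(x,y)$, in reverse order and with inverse letters. Corresponding positions satisfy $|t+\bar t-d(x,y)|\leq R$.
\item[(M3)] Let $\kappa(\theta)\geq0$ be the least integer such that $(x,y)$ and $(x,z)$ have the same marker positions and letters up to position $\langle y,z\rangle_x-\kappa(\theta)$. Then $\int_0^1\kappa\,d\theta$ is bounded independently of $x,y,z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $O(1)$ and all fellow-travelling constants are independent of $L$. Suppose that $g$ contributes a positive value to $\sigma_{xy}(t,\ell)$. Then $g^{-1}xo$ and $g^{-1}yo$ have Gromov products at least $L-O(1)$ with the distinct points $(u_\ell^{-1})^+$ and $v_\ell^+$. Hence $\langle x,y\rangle_g=O(1)$. So a geodesic from $xo$ to $yo$ is within $O(1)$ of $go$ at time $t$. It follows $gA_{u_\ell}$ for time $L-O(1)$ before $t$, and $gA_{v_\ell}$ for time $L-O(1)$ after $t$.

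Let $(t,\ell)$ and $(t',\ell')$ be active with $0\leq t'-t\leq L/2$. Between $t$ and $t'$ the geodesic follows translates of both $A_{v_\ell}$ and $A_{u_{\ell'}}$. As $v_\ell\nsim u_{\ell'}$, we get $t'-t=O(1)$. After $t'$ it follows translates of $A_{v_\ell}$ and $A_{v_{\ell'}}$ for time $L-O(1)$, so $\ell=\ell'$. This proves (M1). An element $g$ which makes $(t,\ell)$ active for $(x,y)$ also makes $(d(y,g),\ell^{-1})$ active for $(y,x)$, which gives (M2).

If $d(x,g)=t$, then $\langle y,z\rangle_g\geq\langle y,z\rangle_x-t$. The definition of $\alpha_u$ therefore gives
\[|\sigma_{xy}(t,\ell)-\sigma_{xz}(t,\ell)|\leq\exp\big(\eps L-\eps(\langle y,z\rangle_x-t)\big).\]
This bounds the measure of the set of $\theta$ for which $(t,\ell)$ is active for just one of the two pairs. Summing over $\ell$ and over $t\leq\langle y,z\rangle_x-j$, we see that the measure of $\{\kappa>j\}$ decays exponentially in $j$, uniformly in $x,y,z$. This proves (M3).
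\end{proof}

Fix such an $L\geq100(R+\delta)$. Let $W_{xz}(s)\in F_2$ be the ordered product of the letters of the markers of $(x,z)$ with position greater than $s$. Put
\[\omega_{xy}(s,z)=\begin{cases}W_{xz}(s)&\text{if }s\leq\langle y,z\rangle_x,\\ W_{yz}(d(x,y)-s)&\text{otherwise.}\end{cases}\]
For a marker $e$ of $(x,y)$ with position $t$, let $\omega(e,z)=\omega_{xy}(t-L/8,z)$. This is the word one reads on the way to $z$ from just before $e$.

\begin{lemma}\label{lem:free}
For large $j$, the map $\ell\mapsto u_\ell^jv_\ell^j$ embeds $F_2$ in $\Gamma$ with the following property. For all $\theta$ and all $x,y,z\in F_2$, the markers $e$ of $(x,y)$ correspond, in order and with their letters, to the edges of the geodesic from $x$ to $y$ in the Cayley tree. Moreover $\omega(e,z)=e_-^{-1}z$, where $e_-$ is the initial vertex of the edge.
\end{lemma}

\begin{proof}
A reduced word gives a path in $X$ made of long segments of translated axes, alternately of type $u_\ell$ and $v_\ell$. Consecutive types are never inverse to each other, so the Gromov products at the corners are bounded. For large $j$, a geodesic with the same endpoints therefore fellow travels this path, with a constant independent of $j$ and $L$.

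If $g=e_-u_\ell^j$ is the corner in the middle of an edge, then $\sigma_{xy}(d(x,g),\ell)=1$ once $j$ is large. Conversely, at an active time the geodesic passes from a long segment of some type $u_\ell$ to one of type $v_\ell$. By inequivalence, this happens only within $O(1)$ of a middle corner. This identifies the markers, and shows that the map is injective.

Finally, $\langle y,z\rangle_x$ is within $O(1)$ of the distance from $x$ to the median of $x,y,z$ in the tree. For large $j$ it is thus more than $L$ away from all marker positions. So the first case in the definition of $\omega(e,z)$ occurs exactly when the edge lies between $x$ and $z$. In both cases we read the reduced word from $e_-$ to $z$.
\end{proof}

Now fix a tuple $(x_0,\dots,x_k)$ in $\Gamma$, and let $\kappa(\theta)$ be the maximum of the constants in (M3) over all triples from it. Let $x,y$ belong to the tuple. A marker of $(x,y)$ is \emph{regular} if its position is more than $\kappa+L$ away from $\langle y,z\rangle_x$ for every $z$ in the tuple. All but $O(1+\kappa)$ markers are regular, with a constant depending only on $k$.

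\begin{lemma}\label{lem:frames}
Let $x,y,y',z$ belong to the tuple, and let $e$ be a regular marker of $(x,y)$ with position $t$ and letter $\ell$.
\begin{enumerate}
\item The corresponding marker $\bar e$ of $(y,x)$ satisfies $\omega(\bar e,z)=\ell^{-1}\omega(e,z)$.
\item If the next marker $e'$ is regular and $\langle y,z\rangle_x$ does not lie between the two positions, then $\omega(e',z)=\ell^{-1}\omega(e,z)$.
\item If $t<\langle y,y'\rangle_x$, then $e$ is also a marker of $(x,y')$, and $\omega(e,z)$ is the same for both pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\lambda=\langle y,z\rangle_x$, so that $\langle x,z\rangle_y=d(x,y)-\lambda$. Consider $\omega_{xy}(s,z)$ on the set $|s-\lambda|>\kappa$. By (M2) and (M3) it is locally constant, except for one jump within $R$ of each marker of $(x,y)$. As $s$ increases through the jump, it is multiplied on the left by the inverse of the letter. This gives (2). It also gives (1), because $\omega_{yx}(d(x,y)-s,z)=\omega_{xy}(s,z)$ for $s\neq\lambda$.

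In (3), regularity gives $t+\kappa+L<\langle y,y'\rangle_x$, so the first claim is (M3). If $t<\lambda$, then $t<\langle y',z\rangle_x$ by hyperbolicity, and both values are $W_{xz}(t-L/8)$.

If $t>\lambda$, then $|\langle y',z\rangle_x-\lambda|\leq\delta$. Put
\[t_y=t+d(z,y)-d(x,y)=t+d(x,z)-2\lambda,\]
and define $t_{y'}$ in the same way, so that $|t_y-t_{y'}|\leq2\delta$. By (M3), $\bar e$ is a marker of $(y,z)$. By (M2) it corresponds to a marker $e^*$ of $(z,y)$ within $2R$ of $t_y$, and $\omega(e,z)^{-1}$ is the product of the letters preceding $e^*$. The same description holds for $y'$. Now
\[\langle y,y'\rangle_z=\langle y,y'\rangle_x-t+\tfrac12(t_y+t_{y'})>t_y+\kappa+L-\delta.\]
So $(z,y)$ and $(z,y')$ have the same markers up to position $t_y+L/2$. By (M1) the two markers $e^*$ coincide, and hence so do the two products.
\end{proof}

\subsection{Extending cocycles}

\begin{proof}[Proof of Theorem~\ref{thm:BFhigher}]
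Let $c$ be a bounded alternating $k$-cocycle on $F_2$. For a marker $e$ with letter $\ell$ put
\[c_e(z_1,\dots,z_{k-1})=c\big(1,\ell,\omega(e,z_1),\dots,\omega(e,z_{k-1})\big).\]
Writing $\sum_{xy}$ for the sum over the markers $e$ of $(x,y)$, define a $\Gamma$-invariant cochain by
\[\Phi_\theta(x_0,\dots,x_{k-1})=\sum\nolimits_{x_0x_1}c_e(x_1,\dots,x_{k-1}).\]
For a fixed argument this is a step function of $\theta$, so $\Phi=\int_0^1\Phi_\theta\,d\theta$ is defined.

Let $\vec\omega_e=(\omega(e,x_1),\dots,\omega(e,x_k))$. The cocycle identity for $c$ on $(1,\ell,\vec\omega_e)$ gives
\begin{align*}
\partial\Phi_\theta(x_0,\dots,x_k)={}&\Big(\sum\nolimits_{x_0x_1}+\sum\nolimits_{x_1x_2}-\sum\nolimits_{x_0x_2}\Big)\,c_e(x_2,\dots,x_k)\\
&+\sum\nolimits_{x_0x_1}\big(c(1,\ell^{-1}\vec\omega_e)-c(1,\vec\omega_e)\big).
\end{align*}
By Lemma~\ref{lem:frames}(2), the second line telescopes, leaving $O(1+\kappa)$ terms.

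In the first line, split each sum at the centre of the triangle $x_0x_1x_2$, and reverse the markers in its second part. By Lemma~\ref{lem:frames}(1) and alternation, $c_{\bar e}=-c_e$ on the tuple for regular $e$. So up to $O(1+\kappa)$ terms, the sum for $(x_i,x_j)$ equals $S_{ij}-S_{ji}$, where $S_{ij}$ is the sum over the markers of $(x_i,x_j)$ before the centre. By Lemma~\ref{lem:frames}(3), $S_{ij}$ does not depend on $j$, again up to $O(1+\kappa)$ terms. The six sums therefore cancel in pairs.

Thus $|\partial\Phi_\theta(x_0,\dots,x_k)|\leq O(1+\kappa(\theta))\,\|c\|_\infty$, and $\partial\Phi$ is bounded by (M3).

If all $x_i$ lie in $F_2$, then by Lemma~\ref{lem:free} the first line vanishes exactly. The second telescopes to
\[c(x_1,x_1,\dots,x_k)-c(x_0,x_1,\dots,x_k)=-c(x_0,\dots,x_k).\]
Hence $-\partial\Phi$ is an exact bounded cocycle on $\Gamma$ which extends $c$.
\end{proof}

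\appendix
\section{Homeomorphism groups}\label{sec:top}

Here $\G$ refers to topological isotopies, submanifolds are locally flat, and closeness is uniform. Facts (F1)--(F4) remain true: see \cite{EK} for (F2) and (F4), and \cite{Ma} for (F3). We need two further results.

\smallskip
\emph{Transversality} (\cite[Essay~III]{KS}, \cite{Q3}, \cite[\S9.5]{FQ}). Let $Z$ be a submanifold with a product neighbourhood $Z\times\R^q$. A submanifold $Y$ is transverse to it if $Y$ agrees near $Z$ with $\tau\times\R^q$, for a submanifold $\tau\subset Z$. This can be arranged near any compact set by an arbitrarily small ambient isotopy of $Y$, fixed near a closed set around which it already holds. For complexes one applies this stratum by stratum.

\smallskip
\emph{Taming} (\cite{Bi}, \cite{DV}). A locally flat $1$-manifold in a smooth manifold of dimension at least three can be made smooth near any compact set by an arbitrarily small ambient isotopy, fixed near a closed set around which it is already smooth.

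\subsection*{Linked elements are dense}
Boxes now have topological coordinates, in which $\rho$ is still required to be smooth. Lemmas~\ref{lem:separate} and~\ref{lem:order} and Proposition~\ref{prop:factor} use only flows in box coordinates, general position and (F4), so they remain valid. We must replace Lemma~\ref{lem:generic}.

Assume that $A$ has a smooth structure, and that a neighbourhood $U$ of $A$ is identified with an open neighbourhood of the zero section in $A\times\R\times\R^q$, where $q=n-a-1$. We use coordinates $(p,w,z)$ and the resulting smooth structure on $U$. Let $Z=U\cap\{z=0\}$. Call $f$ \emph{good} if $f^{-1}C$ agrees near $A$ with $\tau\times\R^q$, where $\tau\subset Z$ is a smooth $e$-manifold transverse to $A$. For $e\leq0$ this just says that $fA\cap C=\emptyset$.

\begin{lemma}\label{lem:topdense}
If the identity is good, then the good linked elements are dense in $\G(N)$.
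\end{lemma}

\begin{proof}
A \emph{push} is the time-one map of a vector field $\chi\,\partial_w$, where $\chi$ is smooth, compactly supported in $U$, and independent of $z$ near $Z$. Every point of $A$ has a neighbourhood $B$ which some push $s$ moves off $A$, and then $\G(B)\subset s^{-1}\G(N-A)s$. By (F2), the pushes and $\G(N-A)$ generate $\G(N)$. So it suffices to show that if $f$ is good and linked and $s$ is a generator, then $fs$ is a limit of good linked elements. For $s\in\G(N-A)$ the element $fs$ is itself good and linked.

Let $s$ be a push, and put $Y=f^{-1}C$. Transversality, relative to $A$, gives $Y$ the form $\tau\times\R^q$ on a neighbourhood $O$ of $Z\cap\supp\chi$. If $e=1$ then $\dim Z\geq3$, and taming makes $\tau$ smooth there. Here the isotopy of $Z$ is extended as a product near $Z$ and then damped out in the $z$-direction. These two steps multiply $f$ on the right by a small element of $\G(N-A)$, so we may assume that they have been done.

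Add to $\chi$ a small generic multiple of a non-negative function of the same kind, supported in $O$ and positive on $Z\cap\supp\chi$. By Sard's theorem, $sA$ is then transverse to $\tau$ in $Z$. Since $s$ is a product near $Z$, the element $fs$ is good.

Cutting $\chi$ off in the $z$-direction gives a push $s'\in\G(O)$ with the same flow on $Z$, so $fs\approx fs'$. In $O$, the submanifolds $A$ and $Y$ and the isotopy to $s'$ are all smooth. Lemma~\ref{lem:generic} links $s'$ to the identity for the pair $(A,Y)$, by moves compactly supported in $O$. Composing with $f$ links $fs'$ to $f$ for the pair $(A,C)$.
\end{proof}

\subsection*{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Suppose first that $M$ is smoothable, but not necessarily compact. We repeat Section~\ref{sec:main} with Lemma~\ref{lem:topdense} in place of Lemma~\ref{lem:generic}. Choosing $Q$ transverse to product neighbourhoods of the open cells of $P$ ensures that the identity is good at each step. We obtain the bounds of Theorem~\ref{thm:bounded}. This covers $n=3$.

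If $M$ is closed and $n\geq5$, it has a handle decomposition ordered by index, with an associated gradient-like flow (\cite[Essay~III]{KS}, \cite{Q1}). Let $P^j$ be the union of the descending cells of index at most $j$, and let $K$ be the union of the ascending cells of index greater than $m$. These are complexes of dimensions $j$ and $n-1-m$, and the cells of each dimension have disjoint product neighbourhoods which are balls. The flow identifies $M-(P\cup K)$ with $\Sigma\times(0,1)$ for a compact level $\Sigma$. Let $\mu$ be the second coordinate, extended by $0$ on $K$ and $1$ on $P$. Lemma~\ref{lem:compress} follows by reparametrising $(0,1)$, and the rest of Section~\ref{sec:main} applies as before.

Finally let $n=4$, and take distinct points $p,p'\in M$. The manifolds $M-p$ and $M-p'$ are smoothable \cite[\S8.2]{FQ}. By Lemma~\ref{lem:topdense} and Proposition~\ref{prop:factor}(1) for $A=\{p\}$ and $C=\{p'\}$, the set $\G(M-p')\,\G(M-p)$ is dense. By (F2), small elements lie in $\G(M-p)\,\G(M-p')$. Hence every element is conjugate into $\G(M-p')\,\G(M-p)$, and the smoothable case applies to both factors.
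\end{proof}

\end{document}
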